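\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cI}{\mathbf I}
\newcommand{\cK}{\mathbf K}
\newcommand{\cS}{\mathbf S}
\newcommand{\cT}{\mathbf T}
\newcommand{\cF}{\mathbf F}
\newcommand{\cG}{\mathbf G}
\newcommand{\cW}{\mathbf W}
\newcommand{\cR}{\mathbf R}
\newcommand{\cL}{\mathbf L}
\newcommand{\cJ}{\mathbf J}
\newcommand{\Ystar}{\mathbf Y^{\star}}
\newcommand{\Str}{\mathsf{stream}}
\newcommand{\suc}{\mathsf{succ}}
\newcommand{\pred}{\mathsf{pred}}
\newcommand{\zero}{\mathsf{zero}}
\newcommand{\num}[1]{\underline{#1}}
\newcommand{\code}[1]{\ulcorner #1\urcorner}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
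\newcommand{\Lam}{\boldsymbol\lambda}
\newcommand{\down}{\mathord\downarrow}
\newcommand{\thH}{\mathcal H}
\newcommand{\thB}{\mathcal B}
\newcommand{\reds}{\twoheadrightarrow}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\NF}{NF}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Recovering Böhm trees in every continuous model]{Recovering Böhm trees
in every continuous model of the $\lambda$-calculus, \emph{via} a definable
least fixed point operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{lambda-calculus, Böhm trees, sensible theories, denotational semantics}

\begin{abstract}
In quantitative semantics, the denotation of a $\lambda$-term is given by the
normal form of its Taylor expansion, hence by its Böhm tree. Scott's continuous
semantics obeys no such law: a reflexive cpo may separate terms with the same
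Böhm tree, and its fixed point combinators need not compute least fixed points.
It has long been asked whether some continuous model has exactly the theory
$\thH$, generated by equating the unsolvable terms.

We show that the law holds in every reflexive cpo after a fixed translation of
terms, which preserves Böhm trees. No algebraicity, extensionality or
effectivity is assumed. The translation rests on a single closed term that acts
as a least fixed point operator in all these models.

We deduce that $\thH$ has no continuous model. Indeed, we exhibit an equation
that holds in all reflexive cpos and does not follow from $\thH$, even with the
$\omega$-rule. Among the classical $\lambda$-theories of Barendregt's kite,
exactly three are theories of reflexive cpos: $\thB$, $\thH^+$ and $\thH^*$.

Finally, we determine which equations hold in all reflexive Scott domains. They
form the theory of one explicit algebraic lattice, and this theory is
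$\Pi^0_2$-complete.
\end{abstract}

\maketitle

\section{Introduction}

The first models of the untyped $\lambda$-calculus were \emph{reflexive cpos}:
complete partial orders $D$ of which the space $[D\to D]$ of continuous maps is
a retract. For $D_\infty$ and $P\omega$, Hyland and Wadsworth proved an
\emph{approximation theorem}: the denotation of a term is the supremum of those
of the finite approximants of its Böhm tree \cite[Chapter 19]{Bar84}.

Quantitative semantics later explained this phenomenon. Ehrhard and Regnier
expand a term $M$ into a series $\tau(M)$ of multilinear terms, and they prove
that the normal form of this series is the expansion of the Böhm tree of $M$
\cite{ER06,ER08}. Vaux derived this commutation from a simulation of
$\beta$-reduction, and extended it to a class of non-deterministic terms
\cite{Vau19}. He proposed to regard $\NF(\tau(M))$ as a generic denotation of
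$M$. For pure terms, a semantics of this kind sees the Böhm tree and nothing
else.

Continuous semantics escapes this analysis. Park showed that a small change in
the construction of $D_\infty$ prevents Curry's combinator from computing least
fixed points \cite{Par76}. Other models equate all unsolvable terms and still
separate fixed point combinators \cite{DDG26}, although these have the same
Böhm tree. So how much of the approximation theorem follows from continuity
alone?

The standard test for this question is the theory $\thH$ generated by equating
the unsolvable terms. It is what remains of Böhm tree equality when passing to
the limit is forbidden. Bucciarelli, Carraro and Salibra record the existence
of a continuous model with theory $\thH$ as a longstanding open problem
\cite{BCS13}. It was raised again in 2026, for filter models \cite{DDG26}.

\subsection{Main results}

We prove that every reflexive cpo has a least closed term $b$, and that a fixed
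closed term $\Ystar$ satisfies
\[ \Ystar f=\sup_k f^k(b) \]
in all reflexive cpos, for all closed $f$ (Theorem \ref{thm:lfp}). We use it to
define a computable translation $M\mapsto M^\star$ of closed terms, which
preserves Böhm trees and satisfies
\[
\NF(\tau(M))=\NF(\tau(N))
\quad\text{iff}\quad
M^\star=N^\star\text{ in every reflexive cpo}
\]
(Theorem \ref{thm:bohm}). Thus the failure of the approximation theorem can
always be repaired by changing the term that represents a Böhm tree, in a way
that does not depend on the model.

We then solve the problem of $\thH$, in a strong form: \emph{no reflexive cpo
has a theory contained in $\thH\omega$}, the closure of $\thH$ under the
$\omega$-rule (Theorem \ref{thm:homega}). This allows us to decide, for each of
the classical $\lambda$-theories, whether it has a continuous model (Theorem
\ref{thm:kite}). The three that do are also theories of relational models
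\cite{BMR18}, the simplest quantitative ones. We moreover show that the theory
of every non-trivial reflexive cpo is $\Pi^0_2$-hard (Theorem \ref{thm:hard}).

For the usual classes of domains, we identify all the equations that continuity
imposes. Two terms are equal in every reflexive Scott domain iff their values
stabilize to the same element in every finite model of reduction (Theorem
\ref{thm:exact}). These equations form the theory of a single model, for which
the above lower bound is attained.

The main difficulty is that an arbitrary cpo comes with no supply of finite
approximations. Two arguments, which may be useful elsewhere, replace them:
\begin{itemize}
\item a diagonal argument produces joins of the elements that behave like the
base point of Park's model, although the cpo need not have joins in general
(Section \ref{sec:park});
\item by restricting a self-applied function to open subsets of its own
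support, we show that a recursion that survives passing to the limit would have
to run on a compact open set (Section \ref{sec:clock}).
\end{itemize}

\subsection{Structure of the paper}

Section \ref{sec:prelim} fixes notations and proves three facts on partial
orders. Section \ref{sec:park} constructs $b$. In Section \ref{sec:clock} we
define a \emph{clock}: a term that returns the identity on every numeral, yet
is a supremum of elements that each fail on some numeral. Section
\ref{sec:approx} derives the least fixed point operator and the approximation
theorem. Section \ref{sec:sensible} treats $\thH\omega$ and the other classical
theories, and Section \ref{sec:exact} describes the theory of Scott domains.

\subsection{Related and future work}

The study of the theories of continuous models was initiated by Honsell and
Ronchi Della Rocca, who found a theory with no such model \cite{HR92}. Salibra
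later found a continuum of them \cite{Sal03}. Those theories were designed for
the purpose. The elements of Section \ref{sec:park} abstract the part played by
the base point of Park's model in \cite{HR92}.

Most other work concerns $\lambda\beta$ and $\lambda\beta\eta$. Selinger proved
that an ordered model with either theory is discrete on closed terms
\cite{Sel03}. Berline, Manzonetto and Salibra excluded effective models
\cite{BMS09}, and Carraro and Salibra treated extensional Scott domains
\cite{CS09}. On the other hand, $\lambda\beta\eta$ has an $\omega_1$-continuous
model \cite{DHP95}. These two theories lie below $\thH\omega$, so they fall
under Theorem \ref{thm:homega}. Sensible theories raise a different problem,
though. To exclude $\lambda\beta$, it is enough to force an equation between
unsolvable terms, or to rule out recursively enumerable theories. Neither says
anything about $\thH$.

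A least theory was known to exist for extensional reflexive cpos \cite{DHP95},
for graph models (see \cite{BMS09}), and for i-models \cite{BCS13}, where its
description is left open. Our description for Scott domains uses Selinger's
finite reduction models \cite{Sel03} and a standard reducibility argument.

In Section \ref{sec:sensible}, the use of terms that push a parameter to
infinity comes from \cite{BBKV78}. Our induction on the rank of
$\omega$-proofs is in the spirit of that paper and of \cite{IS06}. The first
step of Lemma \ref{lem:least} is a classical device \cite{Mar76,Jun89}.

We leave two questions open. We do not describe exactly the equations that hold
in \emph{all} reflexive cpos. And our results cover a filter model only when
all continuous maps are representable in it.

\section{Technical preliminaries}
\label{sec:prelim}

\subsection{Terms and theories}

We follow \cite{Bar84}, and write
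\begin{gather*}
\cI=\lambda x.x,\qquad \cK=\cT=\lambda xy.x,\qquad \cF=\lambda xy.y,\qquad
\cS=\lambda xyz.xz(yz),\\
\delta=\lambda x.xx,\qquad \Omega=\delta\delta,\qquad
\pair{M,N}=\lambda z.zMN.
\end{gather*}
Turing's fixed point combinator is $\Theta$, and $M\cF^j$ is $M$ applied to $j$
copies of $\cF$. Church numerals are written $\num n$. Closed terms $\suc$,
$\pred$, $\zero$ and $\mathsf{eq}$ define successor, predecessor, zero test and
equality test, the last two with values $\cT$ and $\cF$. Recall that a term has
a $\beta$-normal form iff it has a $\beta\eta$-normal form: we call it
\emph{normalizable}.

A \emph{$\lambda$-theory} is a congruence containing $\beta$-conversion. The
theory $\thB$ is equality of Böhm trees. The theory $\thH^+$ (resp.\ $\thH^*$)
equates two terms if they are normalizable (resp.\ solvable) in the same
contexts. The \emph{$\omega$-rule} derives $M=N$ from the equations $MZ=NZ$ for
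all closed $Z$. We may restrict it to closed $M$ and $N$, since the general
case follows by abstracting the free variables and iterating the rule. We write
$\mathcal T\eta$ for the extension of $\mathcal T$ by $\eta$, and
$\mathcal T\omega$ for its closure under the $\omega$-rule, which contains
$\mathcal T\eta$. \emph{Barendregt's kite} consists of
\[
\lambda\beta,\quad \lambda\beta\eta,\quad \lambda\beta\omega,\quad
\thH,\quad \thH\eta,\quad \thH\omega,\quad
\thB,\quad \thB\eta,\quad \thB\omega=\thH^+,\quad \thH^*,
\]
where the equality is proved in \cite{IMP19}.

\begin{fact}
\label{fact:rigid}
If $M$ is normalizable and $\thH\omega\vdash M=N$, then $M=_{\beta\eta}N$.
\end{fact}
Indeed $\thH\omega\subseteq\thB\omega=\thH^+$. So $N$ is normalizable, and
Böhm's theorem shows that the two $\beta\eta$-normal forms coincide.

\subsection{Complete partial orders}

A \emph{dcpo} is a poset in which directed subsets have suprema, and a
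\emph{cpo} is a dcpo with a least element $\bot$. Topological notions refer to
the Scott topology. Thus a set is closed if it is downwards closed and stable
under directed suprema. In particular $\down x=\{y\mid y\le x\}$ is closed.

\begin{lemma}
\label{lem:glue}
Let $g\le h$ be continuous maps between dcpos, and let $V$ be open. The map
equal to $h$ on $V$ and to $g$ outside $V$ is continuous. This construction is
monotone in $g$, $h$ and $V$, and preserves directed suprema and unions.
\end{lemma}
\begin{proof}
The map is monotone because $V$ is upwards closed. A directed set is eventually
in $V$ if its supremum is, and is disjoint from $V$ otherwise. The last
statement is checked pointwise.
\end{proof}

\begin{lemma}
\label{lem:compact}
A compact open subset $V$ of a dcpo has finitely many minimal elements, and
every element of $V$ is above one of them.
\end{lemma}
\begin{proof}
For a chain in $V$, the sets $V\cap\down x$ have the finite intersection
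property, so the chain has a lower bound in $V$. By Zorn's lemma, each element
of $V$ is above a minimal one. Removing any set of minimal elements from $V$
leaves an open set, because a directed set of minimal elements is a singleton.
The open sets obtained by removing all minimal elements but one cover $V$, and
compactness concludes.
\end{proof}

\begin{lemma}
\label{lem:least}
Let $Y$ be a non-empty dcpo with a continuous binary operation, such that every
continuous map $Y\to Y$ has the form $x\mapsto yx$ for some $y\in Y$. Then $Y$
has a least element.
\end{lemma}
\begin{proof}
Every continuous $\varphi:Y\to Y$ has a fixed point: take $yy$, where $y$
represents $x\mapsto\varphi(xx)$.

Suppose that some chain has no lower bound. Extract a coinitial decreasing
family $(y_\alpha)$ indexed by an ordinal. Set $\varphi(x)=y_\alpha$ for the
least $\alpha$ such that $x\not\le y_\alpha$. This map is monotone. It is
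continuous because the conditions $x\not\le y_\alpha$ are open. It has no fixed
point, which is absurd. So every element of $Y$ is above a minimal one.

Suppose that two distinct minimal elements $m_0,m_1$ have an upper bound $u$.
Set $\varphi(x)=u$ when $x$ is not minimal. When $x$ is minimal, set
$\varphi(x)=m_1$ if $xx=m_0$, and $\varphi(x)=m_0$ otherwise. This map is
continuous, since the non-minimal elements form an open set. Let $y$ represent
it, and let $m\le y$ be minimal. Then $mm\le ym=\varphi(m)$. As $\varphi(m)$ is
minimal, $mm=\varphi(m)$, contrary to the definition of $\varphi$.

So each $x$ is above a unique minimal element $\mu(x)$, and $\mu$ is constant
on directed sets. If there were two minimal elements, we could follow $\mu$ by
a map without fixed point on minimal elements, and obtain a continuous map
without fixed point.
\end{proof}

\subsection{Reflexive cpos}

A \emph{reflexive cpo} is a cpo $D$ with continuous maps
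$\mathrm{app}:D\to[D\to D]$ and $\Lam:[D\to D]\to D$ such that
$\mathrm{app}\circ\Lam$ is the identity. We write $xy$ for
$\mathrm{app}(x)(y)$ and $\Lam x.f(x)$ for $\Lam f$. A term with parameters in
$D$ denotes an element of $D$. This element is invariant under
$\beta$-conversion and depends continuously on the parameters, and we usually
identify it with the term. The \emph{theory} of $D$ is the set of equations
between pure terms that hold in $D$. We say $D$ is \emph{non-trivial} if it has
two elements at least or, equivalently, if $\cT\ne\cF$ in $D$.

In Sections \ref{sec:park} to \ref{sec:approx}, $D$ is an arbitrary reflexive
cpo.

\section{Park elements}
\label{sec:park}

In Park's model no closed term denotes $\bot$, so we cannot hope to define
least fixed points by iteration from $\bot$. In this section we find the right
starting point.

\subsection{Basic properties}

\begin{definition}
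An element $c\in D$ is a \emph{Park element} if $c\le\cK$, $c\le\cS$ and
$c\le cc$. It is \emph{finitary} if moreover there are finitely many Park
elements below $c$.
\end{definition}
Park elements include $\bot$ and are stable under directed suprema.

\begin{lemma}
\label{lem:park}
Let $c$ be a Park element.
\begin{enumerate}
\item Every term whose parameters are above $c$ is above $c$. In particular,
$c$ is below all closed terms.
\item For all $y\in D$, $cy$ is the greatest Park element below both $c$ and
$y$.
\item For continuous $f$, we have $c\le\Lam f$ iff $cy\le f(y)$ for all $y$.
\item If $c$ is finitary then $\{y\mid c\le y\}$ is open.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The term is $\beta$-convertible to an applicative combination of $\cK$,
$\cS$ and its parameters.

(2) By (1), $c$ is below each of $\cI$, $\cK c$, $\cK\cK$, $\cK\cS$ and
$\lambda x.cx(cx)$. Applying these inequalities to $y$ shows that $cy$ is a
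Park element below $y$ and $c$. If $c'$ is another, then $c'\le c'c'\le cy$.

(3) One direction follows by application, and the other from
$c\le\lambda x.cx$.

(4) If $c\le\sup_i y_i$ for a directed family, then $c=\sup_i cy_i$. The $cy_i$
take finitely many values, so $c=cy_i\le y_i$ for some $i$.
\end{proof}
We will use (1) and (2) without mention.

\subsection{The greatest Park element}

\begin{lemma}
\label{lem:joins}
Let $B$ be a finite set of Park elements that contains every Park element below
one of its members. Then $B$ has a least upper bound in $D$, and this is a
finitary Park element.
\end{lemma}
\begin{proof}
The proof is by induction on the cardinality of $B$. Let $Y$ be the set of
upper bounds of $B$. It contains $\cK$ and $\cS$, it is stable under
application, and it is open by Lemma \ref{lem:park}(4). Write
$B_x=B\cap\down x$. For $x\notin Y$, the join $\bigvee B_x$ exists by induction
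hypothesis, and it is below all elements of $Y$.

Let $\varphi:Y\to Y$ be continuous. Extend it to $\hat\varphi:D\to D$ by setting
$\hat\varphi(x)=\bigvee B_x$ for $x\notin Y$. The extension is continuous,
because $Y$ is open and, along a directed set, $B_x$ is eventually equal to its
value at the supremum. For $a\in B$ and $x\in D$ we have $ax\in B_x$, hence
$ax\le\hat\varphi(x)$. So $\Lam\hat\varphi\in Y$ by Lemma \ref{lem:park}(3).

Lemma \ref{lem:least} now gives a least element $c$ of $Y$. It is a Park
element, since $\cK,\cS,cc\in Y$. Take $\varphi$ constant with value $c$, so
that $\hat\varphi(x)=\bigvee B_x$ for all $x$. From $c\le\Lam\hat\varphi$ we
get $x=cx\le\bigvee B_x\le x$ for every Park element $x\le c$. Thus $c$ is
finitary.
\end{proof}

It follows that the finitary Park elements form a directed set. We write $b$
for its supremum, which is a Park element.

\begin{lemma}
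\label{lem:shrink}
Let $c\not\le b$ be a Park element, and let $(f_i)$ be a directed family of
continuous maps with supremum $x\mapsto cx$. There are an index $i$ and a Park
element $c'\le c$ such that $c'\not\le b$, and $x\le f_i(x)$ for all Park
elements $x\le c'$.
\end{lemma}
\begin{proof}
The Park elements $c(\Lam f_i)$ have supremum $c(\lambda x.cx)=c$. Let $c'$ be
one that is not below $b$. For a Park element $x\le c'$ we have
$x=c'x\le(\Lam f_i)x=f_i(x)$.
\end{proof}

\begin{theorem}
\label{thm:greatest}
The element $b$ is the greatest Park element.
\end{theorem}
\begin{proof}
Suppose that $c\not\le b$ is a Park element. For each finitary Park element
$a$, set $f_a(x)=cx$ if $cx\not\le b$, and $f_a(x)=a(cx)$ otherwise. By Lemma
\ref{lem:glue} this is a directed family of continuous maps. Its supremum is
$x\mapsto cx$, because $b(cx)=cx$ when $cx\le b$. Take $a$ and $c'$ as in Lemma
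\ref{lem:shrink}. A Park element $x$ below both $c'$ and $b$ satisfies
$x\le f_a(x)=ax\le a$, so there are finitely many such $x$.

Let $\mathcal U$ be the set of Park elements below $c'$ and not below $b$. A
minimal element of $\mathcal U$ would be finitary, hence below $b$. So
$\mathcal U$ has no minimal element. For $y\in\mathcal U$, consider the open
set
\[ O_y=\{x\in D\mid x\not\le y\text{ and }yx\not\le b\}. \]
These sets cover $\mathcal U$, since $x\in O_y$ whenever $y<x$ in
$\mathcal U$.

For finite $\Gamma\subseteq\mathcal U$, set $g_\Gamma(x)=c'x$ if
$c'x\in\bigcup_{y\in\Gamma}O_y$, and $g_\Gamma(x)=b(c'x)$ otherwise. This
directed family has supremum $x\mapsto c'x$. Lemma \ref{lem:shrink} gives
$\Gamma$ and $c''\in\mathcal U$ such that $x\le g_\Gamma(x)$ for all
$x\in\mathcal U\cap\down c''$. Each such $x$ therefore lies in some $O_y$ with
$y\in\Gamma$.

Choose $x\in\mathcal U\cap\down c''$ below as many members of $\Gamma$ as
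possible, and $y\in\Gamma$ with $x\in O_y$. Then $yx\in\mathcal U$ is below
both $x$ and $y$, whereas $x\not\le y$. This contradicts the choice of $x$.
\end{proof}

We will need to compare $b$ with $\delta$. For all $x\in D$,
\begin{equation}
\label{eq:delta}
bx\le\delta x,\qquad\text{and}\qquad bx=\delta x\quad\text{if }x\le b.
\end{equation}
Indeed $bx=(bx)(bx)\le xx$, and $xx\le bx$ if $x\le b$.

\section{A clock for all continuous models}
\label{sec:clock}

Let $C_k\subseteq D$ be the closure of $\{\num n\mid n\ge k\}$, and let
$C=\bigcap_k C_k$ be the set of cluster points of the sequence of numerals. We
look for a term that sends every numeral to $\cI$ and every element of $C$
below $b$.

\subsection{Rejecting lower bounds of numerals}

Define
\[
\cG=\lambda n.\,\Theta\bigl(\lambda c.\,e\,\cI\,(e\,\cK\,(e\,\cS\,(cc)))\bigr),
\qquad\text{where $e$ stands for }\mathsf{eq}\,n\,n.
\]

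\begin{lemma}
\label{lem:guard}
We have $\cG\num n=_\beta\cI$ for all $n$. If $z\in D$ is below two distinct
numerals, then $\cG z\le b$.
\end{lemma}
\begin{proof}
The first statement is immediate. In the second, $e=\mathsf{eq}\,z\,z$ is below
both $\cT$ and $\cF$, so $euv$ is below both $u$ and $v$. The element $q=\cG z$
satisfies $q=e\,\cI\,(e\,\cK\,(e\,\cS\,(qq)))$. It is thus a Park element, and
Theorem \ref{thm:greatest} applies.
\end{proof}

If $D$ is algebraic then $\cG$ is already the term we want, since a compact
element below a cluster point is below infinitely many numerals. In general we
must produce the required compactness ourselves.

\subsection{Compactness from self-application}

Define
\[
\nu=\lambda wvn.\,\delta(wvn),\qquad
\cW=\lambda wn.\,\cG\,n\,\bigl(\zero\,n\,\cI\,((\nu w)(\nu w)(\pred\,n))\bigr).
\]

\begin{lemma}
\label{lem:W}
We have $\cW\cW\num n=_\beta\cI$ for all $n$. For $z\in C$ and $w\in D$, we have
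$\pred\,z\in C$ and $\cW wz\le(\nu w)(\nu w)(\pred\,z)$.
\end{lemma}
\begin{proof}
Let $\cW_0=\cW$ and $\cW_{j+1}=\nu\cW_j$. Then $\cW\cW_j\num0=_\beta\cI$ and
$\cW\cW_j\num{n+1}=_\beta\delta^{j+1}(\cW\cW_{j+1}\num n)$. The first statement
follows by induction on $n$, as $\delta\cI=_\beta\cI$.

By continuity, $\pred$ maps $C_{k+1}$ into $C_k$. The conditions $\cG z\le\cI$
and $\zero\,z\le\cF$ are closed and hold for positive numerals, so they hold on
$C$. The inequality follows.
\end{proof}

The \emph{support} of $w\in D$ is the open set
\[ \supp w=\{(v,z)\in D\times D\mid wvz\not\le b\}. \]
For an open $V\subseteq D\times D$, the \emph{restriction} of $w$ to $V$ is
\[
w|V=\Lam v.\Lam z.
\begin{cases}
\delta(wvz)&\text{if }(v,z)\in V,\\
b(wvz)&\text{otherwise.}
\end{cases}
\]
By \eqref{eq:delta} and Lemma \ref{lem:glue}, $w|V$ is well defined, is
continuous in $w$, and preserves directed unions in $V$. Moreover
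\begin{equation}
\label{eq:restr}
\supp(w|V)\subseteq V\cap\supp w,\qquad\text{and}\qquad
w|V=\nu w\quad\text{if }\supp w\subseteq V.
\end{equation}

We say $w$ is \emph{recurrent} if $(w,z)\in\supp w$ for some $z\in C$. This is
an open condition on $w$. For fixed $V$, the condition $\supp w\subseteq V$ is
closed. We write $O=\supp\cW$.

\begin{lemma}
\label{lem:proper}
If $\supp w\subseteq O$ and $\nu w$ is recurrent, there is an open set $V$ such
that $\supp w\not\subseteq V$ and $w|V$ is recurrent.
\end{lemma}
\begin{proof}
By \eqref{eq:restr}, $\supp(\nu w)\subseteq\supp w$. So the open set
$\{z\mid(\nu w,z)\in\supp w\}$ meets $C$, and it contains $\num n$ for
infinitely many $n$.

Suppose that $\supp w$ is compact. By Lemma \ref{lem:compact}, it contains a
pair $(v,z)$ with $z$ below two distinct numerals. Lemma \ref{lem:guard} gives
$\cG z\le b$, hence $\cW vz\le b$. This contradicts $(v,z)\in O$.

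So $\supp w$ is a directed union of proper open subsets $V_i$. Then
$\nu w=\sup_i w|V_i$, and some $w|V_i$ is recurrent.
\end{proof}

\begin{lemma}
\label{lem:cluster}
For all $z\in C$, $\cW\cW z\le b$.
\end{lemma}
\begin{proof}
Consider the following open subsets of $D\times D$, where $V$ ranges over all
open subsets of $D\times D$:
\begin{align*}
U_*&=\{(w,z)\mid\supp w\not\subseteq O\text{ or }z\notin C\},\\
U_V&=\{(w,z)\mid\supp w\not\subseteq V\text{ and $w|V$ is recurrent}\}.
\end{align*}
They cover $O$. Indeed, if $(w,z)\in O\setminus U_*$ then $\nu w$ is recurrent
by Lemma \ref{lem:W}, and Lemma \ref{lem:proper} applies.

Suppose that $(\cW,z)\in O$ for some $z\in C$. Then $\nu\cW$ is recurrent by
Lemma \ref{lem:W}. By \eqref{eq:restr}, $\nu\cW$ is the directed supremum of
the restrictions of $\cW$ to finite unions of sets of the cover. So $\cW|U$ is
recurrent for some
\[ U=U_*\cup U_{V_1}\cup\dots\cup U_{V_m}. \]

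In particular there are recurrent elements $w$ with
$\supp w\subseteq O\cap U$. Choose one whose support is contained in as many of
$V_1,\dots,V_m$ as possible. Take $z'\in C$ with $(w,z')\in\supp w$. This pair
is in $U$ and not in $U_*$, so it is in some $U_{V_i}$. Then $w|V_i$ is
recurrent and its support is contained in $V_i\cap\supp w$, whereas
$\supp w\not\subseteq V_i$. This contradicts the choice of $w$.
\end{proof}

\subsection{The clock}

In Section \ref{sec:sensible}, it will matter that the clock is a normal form.
Convert $\cW\cW$ to an applicative combination of $\cK$ and $\cS$. Let $P[u]$
be obtained by replacing each $\cK$ with $u\cK$ and each $\cS$ with $u\cS$, so
that $P[\cI]=_\beta\cW\cW$. The term $E[n]=P[n\cI\cI]\,n$ is $\beta$-normal and
begins with the variable $n$. Hence
\[ \cR=\lambda n.\,E[n]\,E[n] \]
is a closed $\beta$-normal form, and it does not depend on $D$.

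\begin{theorem}
\label{thm:clock}
We have $\cR\num n=_\beta\cI$ for all $n$. In every reflexive cpo, $\cR$ is the
supremum of an increasing sequence $(r_k)$ such that $r_k\num k=b$.
\end{theorem}
\begin{proof}
Since $\num n\cI\cI=_\beta\cI$, Lemma \ref{lem:W} gives
$E[\num n]=_\beta\cI$, hence the first statement. For $z\in C$ we have
$z\cI\cI\le\cI$, so $E[z]\le\cW\cW z\le b$ by Lemma \ref{lem:cluster}. Set
\[
r_k=\Lam z.
\begin{cases}
\delta(E[z])&\text{if }z\notin C_k,\\
b(E[z])&\text{if }z\in C_k.
\end{cases}
\]
This is an increasing sequence by Lemma \ref{lem:glue}. By \eqref{eq:delta} the
two cases agree on $C$, so its supremum is $\cR$. Finally
$r_k\num k=b\cI=b$.
\end{proof}

\section{Least fixed points and Böhm trees}
\label{sec:approx}

\subsection{A definable least fixed point operator}

We consult the clock at each unfolding of a recursive definition:
\[
\cL=\lambda rf.\,\Theta\bigl(\lambda yn.\,r\,n\,(f(y(\suc\,n)))\bigr),
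\qquad \Ystar=\lambda f.\,\cL\,\cR\,f\,\num0.
\]

\begin{theorem}
\label{thm:lfp}
For all $f\ge b$, and in particular for all closed terms $f$,
\[ \Ystar f=\sup_k f^k(b). \]
This is the least fixed point of $f$ above $b$. Moreover $b=\Ystar\cI$ is the
least denotation of a closed term.
\end{theorem}
\begin{proof}
The sequence $f^k(b)$ is increasing since $b\le fb$, so its supremum is the
least fixed point above $b$. For all $r\in D$,
\[ \cL\,r\,f\,\num j=r\,\num j\,(f(\cL\,r\,f\,\num{j+1})). \]
We have $r_k\num j\le\cI$ for all $j$, and $r_k\num k=b$. Hence
$\cL\,r_k\,f\,\num0\le f^k(b)$. Taking suprema gives
$\Ystar f\le\sup_k f^k(b)$. Conversely,
$\Ystar f=f^k(\cL\,\cR\,f\,\num k)\ge f^k(b)$. The last statement is the case
$f=\cI$.
\end{proof}

\subsection{The approximation theorem}

Let $\code M$ be the numeral of the Gödel number of $M$. With each closed term
$M$ we associate a closed term $Q_M$. If $M$ has a head redex, whose
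contraction gives $M'$, we set $Q_M=\lambda y.\,y\code{M'}$. If
$M=\lambda\vec x.\,x_iN_1\cdots N_k$, we set
\[
Q_M=\lambda y.\lambda\vec x.\;
x_i\,(y\code{\lambda\vec x.N_1}\vec x)\cdots(y\code{\lambda\vec x.N_k}\vec x).
\]
The map $M\mapsto Q_M$ is computable. Kleene's enumerator is a closed term that
sends $\code N$ to $N$, up to $\beta$, for all closed $N$
\cite[Section 8.1]{Bar84}. So there is a closed term $\Phi$ such that
$\Phi\,y\,\code M=_\beta Q_M\,y$ for all closed $M$. We define
\[ M^\star=\Ystar\,\Phi\,\code M. \]

By Theorem \ref{thm:lfp}, $M^\star=\sup_j\Phi^j(b)\code M$ in $D$. The element
$\Phi^j(b)\code M$ is the finite approximant of the Böhm tree $\BT(M)$ computed
in $j$ steps, where each $\bot$ is read as $b$ applied to the variables in
scope.

We recall that $\NF(\tau(M))=\tau(\BT(M))$ for pure terms, and that $\tau$ is
injective on Böhm trees (\cite{ER06,ER08}; see also
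\cite[Sections 8.4 and 9]{Vau19}).

\begin{theorem}
\label{thm:bohm}
For all closed terms $M$, $\BT(M^\star)=\BT(M)$. For closed terms $M$ and $N$,
the following are equivalent:
\begin{enumerate}
\item $\NF(\tau(M))=\NF(\tau(N))$;
\item $\BT(M)=\BT(N)$;
\item $M^\star=N^\star$ in every reflexive cpo.
\end{enumerate}
\end{theorem}
\begin{proof}
If $M$ is unsolvable, then $\Phi^j(b)\code M=b$ for all $j$, so $M^\star=b$. If
$M$ head reduces to $\lambda\vec x.\,x_iN_1\cdots N_k$, then
\begin{equation}
\label{eq:unfold}
M^\star=\lambda\vec x.\;
x_i\,((\lambda\vec x.N_1)^\star\vec x)\cdots((\lambda\vec x.N_k)^\star\vec x)
\end{equation}
in $D$, because $\Ystar\Phi$ is a fixed point of $\Phi$.

Take $D=P\omega$, whose theory is $\thB$ and in which $\Omega=\bot$
\cite[Section 19.1]{Bar84}. There $b=\Omega$. So $M^\star$ is unsolvable when
$M$ is, and \eqref{eq:unfold} is an equality of Böhm trees. By induction on
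$d$, the terms $(\lambda\vec x.N)^\star\vec x$ and $N$ have the same Böhm tree
up to depth $d$, whenever $\vec x$ contains the free variables of $N$. This
proves the first statement, and also that (3) implies (2).

The equivalence of (1) and (2) was recalled above. For the remaining
implication, we prove by induction on $j$ that $\Phi^j(b)\code M\le N^\star$ in
$D$ whenever $\BT(M)=\BT(N)$. For $j=0$, the left-hand side is $b$. For $j+1$,
if $M$ has a head redex, we apply the induction hypothesis to its head reduct.
Otherwise $M=\lambda\vec x.\,x_iM_1\cdots M_k$, and $N$ head reduces to
$\lambda\vec x.\,x_iN_1\cdots N_k$ with $\BT(M_l)=\BT(N_l)$ for all $l$. We
apply the induction hypothesis to $\lambda\vec x.M_l$ and $\lambda\vec x.N_l$,
and conclude by \eqref{eq:unfold} and monotonicity. Hence $M^\star\le N^\star$,
and the converse holds by symmetry.
\end{proof}

\subsection{Streams}

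Define
$\Str=\lambda h.\,\Ystar(\lambda yn.\pair{hn,y(\suc\,n)})\,\num0$.
The Böhm tree of $\Str\,H$ is that of the infinite list
$\pair{H\num0,\pair{H\num1,\dots}}$.

\begin{lemma}
\label{lem:stream}
For closed $H$ and $H'$, we have $\Str\,H=\Str\,H'$ in $D$ iff
$H\num k=H'\num k$ in $D$ for all $k$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:lfp}, $\Str\,H$ is the supremum of the finite lists
$\pair{H\num0,\dots\pair{H\num k,b}\dots}$. Conversely,
$\Str\,H\,\cF^k\,\cT=H\num k$.
\end{proof}

\begin{theorem}
\label{thm:hard}
The theory of every non-trivial reflexive cpo is $\Pi^0_2$-hard. So is the
intersection of any non-empty family of such theories.
\end{theorem}
\begin{proof}
Given a Turing machine $e$, compute a closed term $\mathsf{halt}_e$ such that
$\mathsf{halt}_e\,\num k\,\num m$ converts to $\cT$ if $e$ halts on $k$ within
$m$ steps, and to $\cF$ otherwise. Set
\[
H_e=\lambda k.\,\Ystar\bigl(\lambda ym.\,
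\mathsf{halt}_e\,k\,m\,\cI\,(y(\suc\,m))\bigr)\,\num0.
\]
By Theorem \ref{thm:lfp}, $H_e\num k=\cI$ if $e$ halts on $k$, and
$H_e\num k=b$ otherwise. In a non-trivial model $b\ne\cI$, since $b\cT=b\cF$.
By Lemma \ref{lem:stream}, $\Str\,H_e=\Str\,(\cK\cI)$ holds iff $e$ halts on
all inputs. This reduction does not depend on the model.
\end{proof}

\section{Sensible theories}
\label{sec:sensible}

The theories $\thH$ and $\thH\eta$ are $\Sigma^0_2$, so Theorem \ref{thm:hard}
already shows that they have no continuous model. This argument cannot reach
$\thH\omega$, which is $\Pi^1_1$-complete \cite{IS06}. We treat it with an
explicit equation.

\subsection{A parameter that no continuous model can see}

Define
\[ \cJ=\lambda wrnx.\;r\,n\,\pair{\cI,\;w\,w\,r\,(\suc\,n)\,x}. \]
We write $\pair{\cI^k;Q}$ for the list $\pair{\cI,\dots\pair{\cI,Q}\dots}$ with
$k$ copies of $\cI$.

\begin{lemma}
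\label{lem:valid}
For all closed $M$ and $N$, the equation
$\cJ\cJ\cR\num0M=\cJ\cJ\cR\num0N$ holds in every reflexive cpo.
\end{lemma}
\begin{proof}
As in the proof of Theorem \ref{thm:lfp},
\[
\cJ\cJ r_k\num0M\le\pair{\cI^k;b}\le\pair{\cI^k;\cJ\cJ\cR\num kN}
=\cJ\cJ\cR\num0N.
\]
Take the supremum over $k$, then exchange $M$ and $N$.
\end{proof}

Let $X_k[x]$ be obtained from $\cJ\cJ\cR\num kx$ by replacing each of $\cJ$,
$\cR$ and $\num k$ with its $\beta\eta$-normal form. This term contains exactly
one $\beta\eta$-redex. Since $\cR\num k=_\beta\cI$, it reduces to
$\pair{\cI,X_{k+1}[x]}$. We write $X_k=X_k[\cI]$.

\begin{lemma}
\label{lem:cofinal}
Every term $\beta\eta$-convertible to $X_k[x]$ reduces to
$\pair{\cI^j;X_{k+j}[x]}$ for some $j$. The same holds with $\cI$ in place of
$x$.
\end{lemma}
\begin{proof}
In either case, write $S_j$ for the $j$-th of these terms. It has exactly one
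redex, and it reduces to $S_{j+1}$ in at least one step. Let $\Rightarrow$ be
parallel $\beta\eta$-reduction, which has the diamond property (see
\cite{Tak95}). By confluence, it suffices to prove that if
$S_j\Rightarrow^nQ$ then $Q$ reduces to some $S_l$.

We use induction on $n$. The claim is clear if $n=0$ or if the first step
contracts nothing. Otherwise that step contracts the only redex, and gives a
term $S'$ such that $S'\reds S_{j+1}$ and $S'\Rightarrow^{n-1}Q$. The diamond
property gives $Q'$ with $Q\reds Q'$ and $S_{j+1}\Rightarrow^{n-1}Q'$. The
induction hypothesis concludes.
\end{proof}

Let $\mathcal X$ be the set of closed terms $Y$ such that
$Y\cF^j=_{\beta\eta}X_k$ for some $j$ and $k$. Its members are solvable. Since
$X_k\cF=_{\beta\eta}X_{k+1}$, we have $Y\in\mathcal X$ iff $Y\cF\in\mathcal X$.

\begin{lemma}
\label{lem:outside}
The term $X_0[\Omega]$ is not in $\mathcal X$.
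\end{lemma}
\begin{proof}
Otherwise $X_j[\Omega]=_{\beta\eta}X_k$ for some $j$ and $k$. By Lemma
\ref{lem:cofinal}, $X_j[\Omega]$ reduces to some $\pair{\cI^l;X_{k+l}}$.

The term $\Omega$ reduces only to itself and is not an abstraction. So every
reduct of $X_j[\Omega]$ has the form $Q[\Omega/x]$, with $Q$ a reduct of
$X_j[x]$. By Lemma \ref{lem:cofinal} again, $x$ is free in $Q$. Hence $\Omega$
is a subterm of $\pair{\cI^l;X_{k+l}}$. But the only redex of that term is not
$\Omega$.
\end{proof}

\subsection{Eliminating the $\omega$-rule}

We show that $\mathcal X$ is stable under $\thH\omega$. A \emph{weak head step}
is a reduction
$(\lambda y.B)A_1A_2\cdots A_r\to B[A_1/y]A_2\cdots A_r$.

\begin{lemma}
\label{lem:spine}
If $Y\in\mathcal X$ then, for some $j$, $Y\cF^j$ reduces by weak head steps to
a term $U_1\cdots U_m$ in which each $U_i$ is normalizable.
\end{lemma}
\begin{proof}
It suffices to reach such a term by arbitrary $\beta$-steps. Indeed, by
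standardization, a term that $\beta$-reduces to $U_1\cdots U_m$ reduces by weak
head steps to some $U'_1\cdots U'_m$ with $U'_i\reds_\beta U_i$.

By Lemma \ref{lem:cofinal}, $Y\cF^j\reds_{\beta\eta}X_l$ for some $j$ and $l$.
Postponing the $\eta$-steps, we obtain $Y\cF^j\reds_\beta Y'\reds_\eta X_l$. So
it is enough to prove the following claim. \emph{If a closed term $Y'$
$\eta$-reduces to $N_1\cdots N_m$, where the $N_i$ are $\beta\eta$-normal, then
some $Y'\cF^i$ $\beta$-reduces to an application of normalizable terms.}

We use induction on the difference between the sizes of $Y'$ and
$N_1\cdots N_m$. Write $Y'=(\lambda y.B)A_1\cdots A_r$. As $N_1$ is closed and
normal, it is an abstraction. Hence $r<m$, the terms $A_1,\dots,A_r$
$\eta$-reduce to the last $r$ of the $N_i$, and
$\lambda y.B\reds_\eta N_1\cdots N_{m-r}$. If $m-r=1$ we are done.

Otherwise the outer abstraction is eventually contracted, so
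$B\reds_\eta N_1\cdots N_{m-r}\,y$, and $y$ occurs exactly once in $B$. We may
assume $r\ge1$, by appending $\cF$ to both terms. Then $Y'$ $\beta$-reduces to
$B[A_1/y]A_2\cdots A_r$, which is smaller and still $\eta$-reduces to
$N_1\cdots N_m$.
\end{proof}

\begin{lemma}
\label{lem:stable}
If $Y\in\mathcal X$, $Y'$ is closed and $\thH\omega\vdash Y=Y'$, then
$Y'\in\mathcal X$.
\end{lemma}
\begin{proof}
Set $\mathcal T_0=\lambda\beta\eta$. For an ordinal $\alpha>0$, write
$\mathcal T_{<\alpha}=\bigcup_{\gamma<\alpha}\mathcal T_\gamma$. Let
$\mathcal T_\alpha$ be the $\lambda$-theory generated by
$\mathcal T_{<\alpha}$ and the equations $M=N$ between closed terms such that:
\begin{enumerate}
\item[(a)] $M$ and $N$ are unsolvable; or
\item[(b)] $\mathcal T_{<\alpha}\vdash MZ=NZ$ for all closed $Z$.
\end{enumerate}
The union of these theories is $\thH\omega$. We prove by induction on $\alpha$
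that $\mathcal X$ is stable under $\mathcal T_\alpha$. This is clear for
$\alpha=0$.

Closed terms that are equal in $\mathcal T_\alpha$ are linked by a finite chain
of closed terms. Each link is either an equation of $\mathcal T_{<\alpha}$, or
has the form $PM=PN$ with $P$ closed and $(M,N)$ as in (a) or (b). These
conditions are symmetric, so we only need to show that $PM\in\mathcal X$
implies $PN\in\mathcal X$.

Take a weak head reduction from $PM\cF^j$ to $U_1\cdots U_m$ as in Lemma
\ref{lem:spine}. We write each of its terms as $Q[M/h]$, where $Q$ has no free
variable other than $h$, in such a way that
\begin{equation}
\label{eq:track}
\mathcal T_{<\alpha}\vdash PN\cF^j\cF=Q[N/h]\,\cF.
\end{equation}
We start with $Q=Ph\cF^j$.

Suppose that at some stage $Q=hQ_1\cdots Q_r$, with $r\ge0$. Case (a) is then
impossible, because $Q[M/h]\in\mathcal X$ is solvable. We replace $Q$ with
$MQ_1\cdots Q_r$. This does not change $Q[M/h]$. It preserves \eqref{eq:track}
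by (b), because in $Q[N/h]\,\cF$ the head $N$ is applied to a closed term.

So at each stage, including the last, we may assume that
$Q=(\lambda y.B)Q_1\cdots Q_r$. A weak head step from $Q[M/h]$ then comes from
a weak head step from $Q$, and this preserves \eqref{eq:track}.

At the end, $Q=Q'_1\cdots Q'_m$ with $Q'_i[M/h]=U_i$. Each $U_i$ is
normalizable, and equal to $Q'_i[N/h]$ in $\thH\omega$. By Fact
\ref{fact:rigid}, $Q[N/h]=_{\beta\eta}Q[M/h]$, so $Q[N/h]\,\cF\in\mathcal X$.
By \eqref{eq:track} and the induction hypothesis,
$PN\cF^{j+1}\in\mathcal X$. Hence $PN\in\mathcal X$.
\end{proof}

\begin{theorem}
\label{thm:homega}
The equation $\cJ\cJ\cR\num0\,\cI=\cJ\cJ\cR\num0\,\Omega$ holds in every
reflexive cpo and is not provable in $\thH\omega$. Hence no reflexive cpo has a
theory contained in $\thH\omega$. In particular, none has theory $\thH$.
\end{theorem}
\begin{proof}
The equation holds by Lemma \ref{lem:valid}. Its left-hand side is in
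$\mathcal X$, and its right-hand side is not, by Lemma \ref{lem:outside}. We
conclude by Lemma \ref{lem:stable}.
\end{proof}

\subsection{The classical theories}

\begin{theorem}
\label{thm:kite}
A theory of Barendregt's kite is the theory of a reflexive cpo iff it is
$\thB$, $\thH^+$ or $\thH^*$.
\end{theorem}
\begin{proof}
The theories $\thB$ and $\thH^*$ are those of $P\omega$ and $D_\infty$
\cite[Chapter 19]{Bar84}, and $\thH^+$ is that of the model of Coppo,
Dezani-Ciancaglini and Zacchi \cite{CDZ87}. Theorem \ref{thm:homega} excludes
all the others except $\thB\eta$.

Let $H=\lambda n.\,n\,(\lambda uxy.x(uy))\,\cI$. The terms $H\num k$ reduce to
$\eta$-expansions of $\cI$ of unbounded depth. By Lemma \ref{lem:stream},
$\Str\,H=\Str\,(\cK\cI)$ in every reflexive cpo that validates $\eta$. But
$\thB\eta$ identifies Böhm trees only up to $\eta$-expansions of bounded size,
so it separates these two streams (\cite[Section 16.4]{Bar84}, \cite{IMP19}).
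\end{proof}

\section{The theory of Scott domains}
\label{sec:exact}

We say a cpo is \emph{finitely approximable} if its identity is the directed
supremum of continuous maps with finite image. Scott domains, bifinite domains
and continuous lattices are of this kind. We describe the equations that hold
in all reflexive cpos of this class.

\subsection{Eventual values}

\begin{definition}[after \cite{Sel03}]
A \emph{finite reduction model} is a finite non-empty poset $A$, with a
monotone binary operation $\cdot$ and a monotone map $p:[A\to A]\to A$, such
that $p(g)\cdot a\le g(a)$ for all monotone $g$ and all $a\in A$.
\end{definition}

The \emph{value} of a term under a valuation $\xi$ in $A$ is given by
\begin{gather*}
\val_\xi(x)=\xi(x),\qquad \val_\xi(MN)=\val_\xi(M)\cdot\val_\xi(N),\\
\val_\xi(\lambda x.M)=p\bigl(a\mapsto\val_{\xi[x:=a]}(M)\bigr).
\end{gather*}
Values can only increase along $\beta$-reduction. By confluence and finiteness,
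the reducts of $M$ have a greatest value. We call it the \emph{eventual value}
$\ev_{A,\xi}(M)$, and omit $\xi$ when $M$ is closed. It is invariant under
$\beta$-conversion.

\begin{lemma}
\label{lem:finite}
If $M$ and $N$ are closed and $\ev_A(M)=\ev_A(N)$ for all finite reduction
models $A$, then $M=N$ in every finitely approximable reflexive cpo $D$.
\end{lemma}
\begin{proof}
Let $r$ range over a directed family of continuous maps with finite image,
whose supremum is the identity. On $A_r=r(D)$, set $a\cdot a'=r(aa')$ and
$p(g)=r(\Lam(g\circ r))$. Then $p(g)\cdot a\le g(r(a))\le g(a)$, so $A_r$ is a
finite reduction model.

The value of $M$ in $A_r$ is computed by the clauses that define its denotation
$\sem M$ in $D$, with $r$ applied after each clause. It depends continuously on
$r$, so these values have supremum $\sem M$. The same holds for each reduct of
$M$. Hence $\sem M$ is the least upper bound of the elements $\ev_{A_r}(M)$,
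and similarly for $N$.
\end{proof}

\subsection{A model that computes all eventual values}

Choose one finite reduction model in each isomorphism class. We call
\emph{atoms} the elements of the disjoint union of these posets. \emph{Tokens}
are defined inductively: an atom is a token, and so is $\mu\to t$ whenever
$\mu$ is a finite set of tokens and $t$ is a token. For a set $d$ of tokens,
$\down d$ is obtained by adding all atoms below an atom of $d$.

Let $\mathbb D$ be the set of those $d$ such that $d=\down d$, ordered by
inclusion. It is a countably based algebraic lattice. Define
\begin{align*}
d\,d'&=\down\bigl(\{t\mid(\mu\to t)\in d\text{ for some }\mu\subseteq d'\}
\cup\{a\cdot a'\mid a\in d\cap A,\ a'\in d'\cap A\}\bigr),\\
\Lam f&=\down\bigl(\{\mu\to t\mid t\in f(\down\mu)\}
\cup\{p(g)\mid g(a)\in f(\down a)\text{ for all }a\in A\}\bigr),
\end{align*}
where $A$ ranges over the chosen models and $g$ over $[A\to A]$. Both
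operations are continuous. In $(\Lam f)d'$, the arrow tokens contribute exactly
$f(d')$. The atoms add nothing, since
$p(g)\cdot a'\le g(a')\in f(\down a')\subseteq f(d')$. So $\mathbb D$ is a
reflexive cpo.

\begin{lemma}
\label{lem:universal}
For every closed term $M$ and each chosen model $A$, the denotation of $M$ in
$\mathbb D$ satisfies $\sem M\cap A=\down\ev_A(M)$.
\end{lemma}
\begin{proof}
If $\xi(x)\in\rho(x)$ for all $x$, then $\val_\xi(N)\in\sem N_\rho$, by a direct
induction on $N$. Applying this to the reducts of $M$ gives
$\ev_A(M)\in\sem M$.

For the other inclusion, fix for each $A$ a valuation $\xi_A$ that takes every
value infinitely often. We associate a set $\|N\|\in\mathbb D$ with each term
$N$, by induction on tokens:
\begin{itemize}
\item an atom $a\in A$ is in $\|N\|$ if $a\le\ev_{A,\xi_A}(N)$;
\item $\mu\to t$ is in $\|N\|$ if $t\in\|NP\|$ for all $P$ such that
$\mu\subseteq\|P\|$.
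\end{itemize}
This set is invariant under $\beta$-conversion of $N$. Moreover
$\|N\|\,\|P\|\subseteq\|NP\|$, because $\ev(N)\cdot\ev(P)\le\ev(NP)$.

We prove that $\sem N_\rho\subseteq\|N\sigma\|$ whenever $\sigma$ is a
substitution and $\rho(x)=\|\sigma(x)\|$ for all $x$. This gives the result.
The proof is by induction on $N$, and only the case $N=\lambda y.B$ remains.
Write $N\sigma=\lambda y.B'$ and $f(d)=\sem B_{\rho[y:=d]}$. By induction
hypothesis, $f(\|P\|)\subseteq\|B'[P/y]\|$ for all $P$.

If $t\in f(\down\mu)$ and $\mu\subseteq\|P\|$, it follows that
$t\in\|(\lambda y.B')P\|$. This settles arrow tokens.

Now suppose that $g(a)\in f(\down a)$ for all $a\in A$. Taking for $P$ a fresh
variable of value $a$, we get $g(a)\le\ev_{A,\xi_A[y:=a]}(B')$. By confluence,
a single reduct $B''$ of $B'$ attains these finitely many eventual values. So
$p(g)\le\val_{\xi_A}(\lambda y.B'')\le\ev_{A,\xi_A}(\lambda y.B')$, as required.
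\end{proof}

\begin{theorem}
\label{thm:exact}
For closed terms $M$ and $N$, the following are equivalent:
\begin{enumerate}
\item $M=N$ in every finitely approximable reflexive cpo;
\item $M=N$ in every reflexive Scott domain;
\item $M=N$ in $\mathbb D$;
\item $\ev_A(M)=\ev_A(N)$ for every finite reduction model $A$.
\end{enumerate}
In particular, there is a least theory of a reflexive Scott domain. It is
$\Pi^0_2$-complete, and it is not contained in $\thH\omega$.
\end{theorem}
\begin{proof}
Clearly (1) implies (2), and (2) implies (3). Lemma \ref{lem:universal} shows
that (3) implies (4), and Lemma \ref{lem:finite} that (4) implies (1).

Condition (4) says that, for every $A$, the value of each reduct of $M$ is
below the value of some reduct of $N$, and conversely. This is a $\Pi^0_2$
statement. We conclude by Theorems \ref{thm:hard} and \ref{thm:homega}, applied
to $\mathbb D$.
\end{proof}

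\end{document}
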